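\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{Restricted volumes and Kodaira's theorem in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\numberwithin{equation}{section}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\begin{abstract}
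We prove that a compact K\"ahler manifold of dimension $n$ is projective as soon as, for one value of $p$ with $0<p<n$, the cone of classes of closed strongly positive $(p,p)$ currents has a rational interior point. We also prove that it is projective if and only if its Hodge structure in degree $2p$ is polarizable. Both results follow from an extension of the Demailly-P\u{a}un theorem to classes with a $(2,0)$ component: restricted volumes detect whether a K\"ahler class contains a metric for which a given holomorphic $2$-form has comass less than one.
\end{abstract}
\maketitle

\section{Introduction}
Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $n\geq 2$ and let $\alpha$ be a nef $(1,1)$ class. If $V\subset X$ is an irreducible analytic subvariety of positive dimension, the numerical restricted volume of $\alpha$ along $V$ (see \cite{BoT,CT2}) is the intersection number
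$$\int_V\alpha^{\dim V}.$$
These numbers determine the K\"ahler cone, by a theorem of Demailly-P\u{a}un \cite{DP}, and the non-K\"ahler locus of $\alpha$, by a theorem of Collins-Tosatti \cite{CT}. The corresponding theory for big classes was developed in \cite{CT2}, see also \cite{WN,Vu,To}. The theme of these works is that transcendental classes obey the same laws as line bundles. Here we use restricted volumes to study the complementary question of which kinds of positivity force a K\"ahler manifold to be algebraic.

In degree $2$ the answer is Kodaira's embedding theorem \cite{Ko}. To formulate it in higher degree, let $p+q=n$, and recall from \cite[Chapter III]{Dem} that a real $(q,q)$ form is weakly positive if its restriction to every complex $q$-plane is nonnegative, and that a $(p,p)$ current is strongly positive if it is nonnegative on all smooth weakly positive $(q,q)$ forms. Effective cycles and products of K\"ahler forms are strongly positive. We say that a class $\gamma\in H^{p,p}(X,\R)$ is {\em big} if it contains a closed current $T$ such that $T-\ve\omega^p$ is strongly positive for some $\ve>0$. Equivalently, $\gamma$ is an interior point of the cone of classes of closed strongly positive currents. Our main result is the following.

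\begin{thm}\label{main}
Let $X$ be a compact K\"ahler manifold of dimension $n$ and let $1\leq p\leq n-1$. Then $X$ is projective if and only if $H^{2p}(X,\Q)$ contains a big class.
\end{thm}

For $p=1$ this is the strengthening of Kodaira's theorem due to Moishezon \cite{Mo} and Ji-Shiffman \cite{JS}. For $p=n-1$ the big classes form the interior of the dual K\"ahler cone \cite{DP}, and the question goes back to Oguiso-Peternell \cite{OP2}. See \cite{Hu,OP1} for surfaces, and Lin \cite{Lin} for Ricci-flat manifolds and for results on threefolds.

Theorem \ref{main} includes these two extreme degrees, but its main content is in the range $2\leq p\leq n-2$, where we know of no earlier result. In this range positivity is no longer governed by $(1,1)$ classes. Indeed, Example \ref{torus} gives a non-projective torus with an effective cycle of codimension $2$ whose class dominates $\ve\omega^2$ when tested against all products of nef classes. The same example shows that Theorem \ref{main} fails if strong positivity is replaced by weak positivity.

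Our second result says that projectivity can be read off a single Hodge structure, without knowing the cup product or the K\"ahler cone. We write $\NS_\Q=H^2(X,\Q)\cap H^{1,1}(X)$.

\begin{thm}\label{polar}
For a compact K\"ahler manifold $X$ of dimension $n\geq 2$ the following are equivalent:
\begin{itemize}
\item[(a)] $X$ is projective;
\item[(b)] the Hodge structure $H^{2p}(X,\Q)$ is polarizable for some $1\leq p\leq n-1$;
\item[(c)] the Hodge structure $H^2(X,\Q)/\NS_\Q$ is polarizable.
\end{itemize}
\end{thm}

The polarizations in (b) and (c) are abstract bilinear forms, which are not assumed to come from a class on $X$. In particular, two compact K\"ahler manifolds with isomorphic rational Hodge structures in degree $2$ are either both projective or both non-projective. We also obtain the following two consequences. The first one refines Kodaira's theorem that a non-projective K\"ahler manifold has $h^{2,0}>0$.

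\begin{cor}\label{forms}
If a compact K\"ahler manifold $X$ is not projective, then it carries a holomorphic $2$-form $\sigma\neq 0$ such that $f^*\sigma=0$ for every holomorphic map $f:Y\to X$ from a projective manifold.
\end{cor}

\begin{cor}\label{fujiki}
A compact complex manifold $X$ in Fujiki's class $\mathcal{C}$ is Moishezon if and only if $H^2(X,\Q)$ is polarizable.
\end{cor}

These results are deduced from a new numerical criterion for positivity. We call a complex $2$-form {\em twisted} if it has the shape
$$\zeta=\theta+\sigma-\ov{\sigma},$$
with $\theta$ a real $(1,1)$ form and $\sigma$ a $(2,0)$ form. Note the minus sign: $\zeta$ is not real unless $\sigma=0$. We say that $\zeta$ is {\em positive} if $\theta>0$ and the comass
$$|\sigma|_\theta=\max\{|\sigma(u,v)|\ :\ u,v\in T^{1,0}_xX,\ |u|_\theta=|v|_\theta=1\}$$
is less than $1$ at every point $x$. The classes of closed twisted forms make up the real vector space
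$$\cH=\{\alpha+[\sigma]-[\ov{\sigma}]\ :\ \alpha\in H^{1,1}(X,\R),\ \sigma\in H^0(X,\Omega_X^2)\}\subset H^2(X,\C).$$
The classes of closed positive twisted forms make up an open convex cone $\cQ\subset\cH$, whose intersection with $H^{1,1}(X,\R)$ is the K\"ahler cone. For $z\in\cH$ the numbers $\int_Vz^{\dim V}$ are real, and we still call them restricted volumes.

\begin{thm}\label{nakai}
The cone $\cQ$ is a connected component of the set $\mathcal{P}$ of classes $z\in\cH$ which satisfy
$$\int_Vz^{\dim V}>0$$
for all irreducible analytic subvarieties $V\subset X$ of positive dimension.
\end{thm}

For classes of type $(1,1)$ this is the Demailly-P\u{a}un theorem. In general it gives a formula which resembles the one for Seshadri constants:

\begin{cor}\label{comass}
Let $\alpha$ be a K\"ahler class and $\sigma\neq 0$ a holomorphic $2$-form. For $V$ as above let $t_V\in(0,\infty]$ be the first positive root of the polynomial $t\mapsto\int_V(\alpha+t[\sigma]-t[\ov{\sigma}])^{\dim V}$, with $t_V=\infty$ if there is none. Then
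$$\inf_{\theta}\,\sup_X|\sigma|_\theta=\max_V\frac{1}{t_V},$$
where $\theta$ runs over the K\"ahler forms in $\alpha$.
\end{cor}

The link with projectivity is that restricted volumes are polynomials with rational coefficients, invariant under the Hodge group (or special Mumford-Tate group) of $H^2(X,\Q)$. This group does not preserve $H^{1,1}$ in general, so it does not act on the K\"ahler cone. However, it has a real form which acts on $\cH$. Let $G$ be the identity component of this real form, see Section \ref{sect6}.

\begin{thm}\label{group}
The group $G$ preserves the cone $\cQ$, and $X$ is projective if and only if $G$ is compact.
\end{thm}

Thus on a non-projective manifold the orbit of $[\omega]$ provides an unbounded family of closed positive twisted forms. The $(q,q)$ parts of their $q$-th powers are weakly positive and have unbounded mass, while their pairing with any rational $(p,p)$ class stays constant. This proves Theorem \ref{main}.

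Let us indicate the ideas that we borrow. The relation between polarizations and the compactness of a twisted real form of the Hodge group is due to Deligne, see \cite[Section 3]{De}. The proof of Theorem \ref{nakai} follows the inductive plan of \cite{DP}. It uses a Monge-Amp\`ere equation for twisted forms, for which we adapt the estimate of Aubin and Yau \cite{Au,Ya}. Mass concentration is replaced by the duality argument of Lamari, Chiose and Popovici \cite{La,Chi,Po}, and currents are regularized by the method of B\l ocki-Ko\l odziej \cite{BK} in the form given to it by G. Chen \cite{Ch}. Numerical criteria for other fully nonlinear equations, proved along related lines, can be found in \cite{Ch,DaP,So,CLT,FM,FLZZ}.\\

The paper is organized in the following way. Section \ref{sect2} contains the basic properties of twisted classes, and in Section \ref{sect3} we solve the Monge-Amp\`ere equation. In Section \ref{sect4} we construct and regularize positive currents, and in Section \ref{sect5} we prove Theorem \ref{nakai} and Corollary \ref{comass}. Theorem \ref{group} is proved in Section \ref{sect6}. Theorems \ref{main} and \ref{polar}, and Corollaries \ref{forms} and \ref{fujiki}, are proved in Section \ref{sect7}.

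\section{Restricted volumes of twisted classes}\label{sect2}
In Sections \ref{sect2} to \ref{sect5}, $(X,\omega)$ is a connected compact K\"ahler manifold of any dimension $n\geq 1$.

For a form $\eta$ of type $(a,b)$ put $\iota(\eta)=(\sqrt{-1})^{b-a}\,\ov{\eta}$. The map $\iota$ is conjugate linear and multiplicative, it is the usual conjugation on $(q,q)$ forms, and the $2$-forms that it fixes are exactly the twisted ones. Hence the $(q,q)$ part of a product of $q$ twisted forms is real. In particular, restricted volumes of classes in $\cH$ are real.

Let $J$ be the complex structure. To a twisted form $\zeta=\theta+\sigma-\ov\sigma$ we associate the sesquilinear form
$$h_\zeta(u,v)=\zeta(u,J\ov{v})$$
on $T^{1,0}X\oplus T^{0,1}X$. In local holomorphic coordinates $w^j$ write
$$\theta=\sqrt{-1}\sum\theta_{j\ov{k}}\,dw^j\wedge d\ov{w}^k,\qquad\sigma_{jk}=\sigma(\partial_j,\partial_k).$$
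In the frame $\partial_1,\dots,\partial_n,\partial_{\ov 1},\dots,\partial_{\ov n}$ the matrix of $h_\zeta$ is
\begin{equation}\label{matrix}
M(\zeta)=\begin{pmatrix}\Theta&S\\ S^*&\Theta^t\end{pmatrix},\qquad \Theta=(\theta_{j\ov k}),\quad S=\sqrt{-1}\,(\sigma_{jk})=-S^t.
\end{equation}
The matrices of this shape are the Hermitian matrices which satisfy $J_0M^tJ_0^{-1}=M$, where $J_0=\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$. This set is stable under taking inverses and real polynomials.

For $u,v\in T^{1,0}X$ we have
$$h_\zeta(u+\ov v,u+\ov v)=|u|^2_\theta+|v|^2_\theta-2\,\mathrm{Im}\,\sigma(u,v),$$
where $|u|_\theta^2=\sum\theta_{j\ov k}u^j\ov{u^k}$. Therefore $\zeta$ is positive if and only if $h_\zeta$ is positive definite. Inequalities between twisted forms will always refer to $h_\zeta$, and for real $(1,1)$ forms they have their usual meaning. The pullback of a positive twisted form by a holomorphic map is semipositive, and it is positive where the map is an immersion.

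\begin{lem}\label{linear}
Let $\zeta,\zeta_1,\dots,\zeta_n$ be positive twisted forms and $\eta$ a twisted form at a point, and let $\beta=\sqrt{-1}\sum dw^j\wedge d\ov{w}^j$.
\begin{itemize}
\item[(i)] We have
$$\zeta^n=(\det M(\zeta))^{\frac12}\beta^n,\qquad \frac{n\,\eta\wedge\zeta^{n-1}}{\zeta^n}=\frac12\tr\big(M(\zeta)^{-1}M(\eta)\big).$$
\item[(ii)] For $1\leq q\leq n$, the form $\zeta_1\wedge\dots\wedge\zeta_q$ restricts to a strictly positive volume form on every complex $q$-plane.
\item[(iii)] If $n\geq2$ and $\eta\wedge\zeta_1\wedge\dots\wedge\zeta_{n-1}=0$, then $\eta^2\wedge\zeta_2\wedge\dots\wedge\zeta_{n-1}\leq 0$.
\end{itemize}
\end{lem}
\begin{proof}
Define a real polynomial $P$ on the space of twisted forms by $\eta^n=P(\eta)\beta^n$. It is a constant multiple of the Pfaffian of $\eta$. The matrix of the skew form $\eta$ is the product of $M(\eta)$ and a constant invertible matrix, so $P^2$ is a constant multiple of $\det M$. Evaluating at $\beta$ gives $P^2=\det M$. The cone of positive forms is convex and contains $\beta$, so $P>0$ there. This is the first formula in (i), and the second one is its logarithmic derivative.

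It also follows that $t\mapsto P(\eta+t\beta)$ has only real roots, and that they are all negative exactly when $\eta>0$. In other words $P$ is a hyperbolic polynomial, and its cone is the cone of positive forms. G\aa rding \cite{Ga} proved that a hyperbolic polynomial is hyperbolic with respect to every point of its cone, and that its derivative in the direction of such a point is again hyperbolic, with a cone containing the original one, and of the same sign there. Differentiating $n$ times gives $\zeta_1\wedge\dots\wedge\zeta_n>0$, and (ii) follows by applying this to a $q$-plane. Differentiating $n-2$ times shows that the quadratic polynomial
$$t\mapsto(\eta+t\zeta_1)^2\wedge\zeta_2\wedge\dots\wedge\zeta_{n-1}$$
has real roots. Under the assumption in (iii) it has no linear term, and its leading coefficient is positive, so its constant term is nonpositive.
\end{proof}

\begin{rem}
The map $v\mapsto J\ov v$ is a quaternionic structure on the complexified tangent space, and $P$ is the Moore determinant. The same polynomial defines the quaternionic Monge-Amp\`ere operator on hypercomplex manifolds \cite{AV}. Here $X$ carries no structure besides its complex structure.
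\end{rem}

Suppose now that $\zeta=\theta+\sigma-\ov\sigma$ is smooth and closed. The $(2,1)$ part of $d\zeta$ is $\partial\theta+\ov\partial\sigma$, and the conjugate of the $(1,2)$ part is $\partial\theta-\ov\partial\sigma$. Hence $\theta$ is closed and $\sigma$ is holomorphic. By the $\partial\ov\partial$-lemma, the closed twisted forms cohomologous to $\zeta$ are the forms
$$\zeta_\vp=\zeta+\ddbar\vp,\qquad\vp\in C^\infty(X,\R).$$
Lemma \ref{linear} (ii) shows that $\cQ\subset\mathcal{P}$, and that for $z\in\cQ$ the numbers
$$m_j(z)=\int_Xz^j\wedge\omega^{n-j},\qquad 0\leq j\leq n,$$
are positive. We fix a norm on $\cH$.

\begin{lem}\label{mass}
There is a constant $C$ such that $\|z\|\leq Cm_1(z)$ for all $z\in\cQ$.
\end{lem}
\begin{proof}
Let $\zeta\in z$ be positive. The entries of a positive Hermitian matrix are bounded by its trace, so $|\zeta|_\omega\,\omega^n\leq C\zeta\wedge\omega^{n-1}$. The $L^1$ norm of a closed form controls its class, by Poincar\'e duality.
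\end{proof}

Next we have the Khovanskii-Teissier inequalities. The proof is the one of Gromov \cite{Gr} for K\"ahler classes (cf. \cite{Xi} for other hyperbolic polynomials).

\begin{lem}\label{concave}
For $z\in\cQ$ the sequence $\log m_j(z)$ is concave. In particular, for $1\leq q\leq n$,
\begin{equation}\label{kt}
m_1(z)^{n-q}\,m_n(z)^{q-1}\leq m_q(z)^{n-1}.
\end{equation}
\end{lem}
\begin{proof}
Let $\zeta\in z$ be positive, fix $1\leq j\leq n-1$, and put $\Pi=\zeta^{j-1}\wedge\omega^{n-j-1}$ and $c=m_j/m_{j-1}$. The $(n-1,n-1)$ part of $\omega\wedge\Pi$ is real, closed and strictly positive. Thus the operator $u\mapsto\ddbar u\wedge\omega\wedge\Pi$ is elliptic and self-adjoint, and its image consists of the real top forms with integral zero. Since $\int_X(\zeta-c\omega)\wedge\omega\wedge\Pi=0$, there is a real function $u$ such that $\eta=\zeta_u-c\omega$ satisfies $\eta\wedge\omega\wedge\Pi=0$ everywhere. By Lemma \ref{linear} (iii),
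$$0\geq\int_X\eta^2\wedge\Pi=m_{j+1}-2cm_j+c^2m_{j-1}=m_{j+1}-\frac{m_j^2}{m_{j-1}}.\qedhere$$
\end{proof}

\section{A Monge-Amp\`ere equation}\label{sect3}
The purpose of this section is to prove the following analog of the Aubin-Yau theorem.

\begin{thm}\label{ma}
Let $\zeta$ be a closed positive twisted form on $X$, let $f\in C^\infty(X,\R)$ and let $\lambda>0$. Then there is $\vp\in C^\infty(X,\R)$ such that
\begin{equation}\label{eq}
\zeta_\vp>0,\qquad\zeta_\vp^n=e^{\lambda\vp+f}\omega^n.
\end{equation}
\end{thm}
\begin{proof}
Write $\zeta^n=e^{f_0}\omega^n$. We use the continuity method, replacing $f$ by $(1-t)f_0+tf$. For $t=0$ we have the solution $\vp=0$. Given a solution $\vp$, write $M=M(\zeta_\vp)$ in local coordinates, with blocks $\Theta=(\theta_{j\ov k})$ and $S$ as in \eqref{matrix}. The matrix $M^{-1}$ has the same shape, so its diagonal blocks are $A$ and $A^t$ for some $A>0$. By Lemma \ref{linear} (i),
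$$Lu:=\frac{n\,\ddbar u\wedge\zeta_\vp^{n-1}}{\zeta_\vp^n}=\tr(AU),\qquad U=(\partial_j\partial_{\ov k}u).$$
The linearized operator $L-\lambda$ is elliptic and invertible, which gives openness. It remains to prove a priori estimates for \eqref{eq}, with constants which are uniform along the path.

At a maximum point of $\vp$ we have $0<\zeta_\vp\leq\zeta$, hence $\lambda\vp+f\leq f_0$, and at a minimum point the opposite inequality holds. So $|\vp|\leq C$.

Let $\Lambda$ be the largest eigenvalue with respect to $\omega$ of the $(1,1)$ part of $\zeta_\vp$, and let $x_0$ be a maximum point of $\log\Lambda-B\vp$, with $B$ a large constant. Choose normal coordinates for $\omega$ at $x_0$ in which $\theta_{1\ov1}(x_0)=\Lambda(x_0)$. The smooth function
$$\log\theta_{1\ov1}-\log\omega_{1\ov1}-B\vp$$
then has a local maximum at $x_0$. From now on we compute at this point.

The equation reads $\frac12\log\det M=\lambda\vp+f+\log\det(\omega_{j\ov k})$, and we apply $\partial_1\partial_{\ov1}$ to it. Since $\zeta_\vp$ is closed, the entries of $S$ are holomorphic, and $\partial_1\partial_{\ov1}\theta_{j\ov k}=\partial_j\partial_{\ov k}\theta_{1\ov1}$. Using also $\partial_1\partial_{\ov 1}\vp\geq-C$, we get
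\begin{equation}\label{twice}
L\theta_{1\ov1}\geq\frac12\tr(M^{-1}NM^{-1}N^*)-C,\qquad
N=\partial_1M=\begin{pmatrix}\partial_1\Theta&\partial_1S\\0&\partial_1\Theta^t\end{pmatrix}.
\end{equation}
Let $v$ be the column vector with entries $v_j=\partial_j\theta_{1\ov1}=\partial_1\theta_{j\ov1}$. We claim that
\begin{equation}\label{third}
\tr(M^{-1}NM^{-1}N^*)\geq\frac{2}{\Lambda}v^*Av.
\end{equation}
Denote by $e_1,\dots,e_{2n}$ the standard basis of $\C^{2n}$. As $S_{11}=0$, the vectors $b_1=\Lambda^{-1/2}e_1$ and $b_2=\Lambda^{-1/2}e_{n+1}$ can be completed to a basis with $b_k^*Mb_l=\delta_{kl}$. Then $M^{-1}=\sum b_kb_k^*$, and the left side of \eqref{third} equals $\sum_{k,l}|b_k^*Nb_l|^2$. From the shape of $N$ we read off
$$Ne_1=\begin{pmatrix}v\\0\end{pmatrix},\qquad e_{n+1}^*N=(0,\ v^t),\qquad e_{n+1}^*Ne_1=0.$$
So the terms with $l=1$ add up to $\Lambda^{-1}v^*Av$, the terms with $k=2$ add up to $\Lambda^{-1}v^tA^t\ov v=\Lambda^{-1}v^*Av$, and the only term common to the two groups vanishes. This proves \eqref{third}.

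Combining \eqref{twice} and \eqref{third} gives
$$L\log\theta_{1\ov1}=\frac{L\theta_{1\ov1}}{\Lambda}-\frac{v^*Av}{\Lambda^2}\geq-\frac C\Lambda.$$
We also have $L\log\omega_{1\ov1}\leq C_1\tr A$, where $C_1$ depends on the curvature of $\omega$. Choose $c>0$ with $\zeta\geq c\omega$ on $X$. Then
$$L\vp=n-\frac12\tr(M^{-1}M(\zeta))\leq n-c\tr A.$$
With $B=(C_1+1)/c$, the maximum principle gives $\tr A\leq Bn+C/\Lambda$ at $x_0$. If $\Lambda(x_0)\geq1$, this bounds $\tr M^{-1}=2\tr A$. Since $\det M\leq C$ by the equation, all eigenvalues of $M$ are then bounded. In either case $\Lambda(x_0)\leq C$, and so $\Lambda\leq C$ on $X$. This bounds the trace of $M$ in unitary frames, and since $\det M\geq C^{-1}$ we conclude that
\begin{equation}\label{c2}
C^{-1}\omega\leq\zeta_\vp\leq C\omega\quad\textrm{on }X.
\end{equation}

For the $C^{2,a}$ estimate we argue as in \cite{Wa,TWWY}. By \eqref{c2} the Laplacian of $\vp$ is bounded, so $\vp$ is bounded in $C^1$. In a fixed chart we have $C^{-1}I\leq M\leq CI$, and by the concavity of $\log\det$,
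$$\log\det M=\min_{C^{-1}I\leq R\leq CI}\Big\{\log\det R-2n+\tr\Big(R^{-1}\big(M(\zeta)+M(\ddbar\vp)\big)\Big)\Big\}.$$
The right side is a function $F(D^2\vp,x)$ which makes sense for all real Hessians. It is a minimum of uniformly elliptic affine functions of $D^2\vp$, hence concave and uniformly elliptic, and $|F(\cdot,x)-F(\cdot,y)|\leq C|x-y|$. For such an operator and a Lipschitz right hand side, the Evans-Krylov-Caffarelli theorem \cite[Theorems 6.6 and 8.1]{CC} gives an interior $C^{2,a}$ bound for some $a>0$. The higher order bounds follow from the Schauder estimates.
\end{proof}

\section{Technical lemmas}\label{sect4}
A twisted current is a twisted form with distribution coefficients. We write $T\geq0$ if in local coordinates $\xi^*M(T)\xi$ is a positive measure for every $\xi\in\C^{2n}$. If $\zeta$ is smooth and $u$ is a real distribution with $\zeta+\ddbar u\geq0$, then the upper left block of \eqref{matrix} shows that $u$ is given by a quasi-psh function.

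Define an inner product on twisted forms by $\langle\eta,\zeta\rangle=\frac12\tr(M(\eta)M(\zeta))$, computed in a unitary frame for $\omega$. Then $\langle\omega,\ddbar u\rangle=\Delta_\omega u$. Let us call a smooth twisted form $\eta$ {\em admissible} if $\eta>0$ and
$$\int_X\langle\eta,\ddbar u\rangle\,\omega^n=0\quad\textrm{for all }u\in C^\infty(X,\R).$$
For example, $\omega$ is admissible. Finally, let $\mathcal{E}$ be the convex cone of currents $T-\ddbar u$, where $T\geq0$ is a twisted current and $u$ is a real distribution. The following is a version of Lamari's lemma \cite{La}.

\begin{lem}\label{lamari}
The cone $\mathcal{E}$ is weakly closed. It contains every smooth twisted form $\zeta$ such that $\int_X\langle\eta,\zeta\rangle\,\omega^n\geq0$ for all admissible $\eta$.
\end{lem}
\begin{proof}
If a net $T_i-\ddbar u_i$ converges, then so do the masses $\int_X\langle\omega,T_i\rangle\,\omega^n$. After passing to a subnet, $T_i\to T\geq0$. Then $\Delta_\omega u_i$ converges, and so does $u_i$ if it is normalized to have integral zero. Hence the limit lies in $\mathcal{E}$.

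If $\zeta\notin\mathcal{E}$, the Hahn-Banach theorem gives a smooth twisted form $\eta$ which is nonnegative on $\mathcal{E}$ and negative on $\zeta$. It annihilates all forms $\ddbar u$. At any point $x$, the projection onto the negative eigenspaces of $M(\eta)$ is a real polynomial in $M(\eta)$, so it is the matrix of a semipositive twisted form. Testing $\eta$ against this form times the Dirac mass at $x$, we see that $\eta\geq0$. Then for small $\delta>0$ the form $\eta+\delta\omega$ is admissible and negative on $\zeta$.
\end{proof}

We combine this with Theorem \ref{ma}, following \cite{Chi,Po}.

\begin{lem}\label{current}
Let $\zeta$ be a closed twisted form whose class $z$ lies in $\ov{\cQ}$ and satisfies $\int_Xz^n>0$. Then there are a quasi-psh function $\vp$ and $\ve>0$ such that $\zeta+\ddbar\vp\geq\ve\omega$.
\end{lem}
\begin{proof}
We first show that
\begin{equation}\label{quant}
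z\in\cQ\quad\Longrightarrow\quad\zeta-\frac{m_n(z)}{2n\,m_{n-1}(z)}\,\omega\in\mathcal{E}.
\end{equation}
For this we may assume that $\zeta>0$. Let $\eta$ be admissible, and scale it so that $\mu=\langle\eta,\omega\rangle\,\omega^n$ is a probability measure. For $\lambda>0$, Theorem \ref{ma} gives a function $u$ with $\zeta_u>0$ and $\zeta_u^n=e^{\lambda u}\mu$. If $\kappa$ is the least eigenvalue of $M(\zeta_u)$ in a unitary frame, then by Lemma \ref{linear} (i),
$$\langle\eta,\zeta_u\rangle\,\omega^n\geq\kappa\,\mu,\qquad 2n\,\omega\wedge\zeta_u^{n-1}\geq\kappa^{-1}\zeta_u^n=\kappa^{-1}e^{\lambda u}\mu.$$
We integrate, and use that $\eta$ is admissible together with the inequalities of Cauchy-Schwarz and Jensen:
$$2n\,m_{n-1}(z)\int_X\langle\eta,\zeta\rangle\,\omega^n\geq\left(\int_Xe^{\lambda u/2}\mu\right)^2\geq\exp\left(\lambda\int_Xu\,\mu\right).$$
Now $\ddbar u$ is bounded below by a fixed form, so $\int_Xu\,\mu\geq\sup_Xu-C$ with $C$ independent of $\lambda$. Moreover $e^{\lambda\sup u}\geq\int_Xe^{\lambda u}\mu=m_n(z)$. So the right side is at least $e^{-C\lambda}m_n(z)$. We let $\lambda\to0$ and apply Lemma \ref{lamari}, which gives \eqref{quant}.

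If $z\in\ov\cQ$ and $\int_Xz^n>0$, then $z+t[\omega]\in\cQ$ for $t>0$, and the constant in \eqref{quant} for this class stays above some $\ve>0$ as $t\to0$. Hence $\zeta+t\omega-\ve\omega\in\mathcal{E}$, and since $\mathcal{E}$ is closed, $\zeta-\ve\omega\in\mathcal{E}$.
\end{proof}

The inequality in Lemma \ref{current} is not a lower bound for $\ddbar\vp$ by a fixed form, so Demailly's regularization theorem does not apply to it directly. It is preserved by convolutions and by maxima, and we use these instead, as in \cite{BK,Ch}. Lelong numbers $\nu(\vp,x)$ are normalized so that $\log|w|$ has Lelong number $1$ at the origin.

\begin{lem}\label{glue}
Let $\zeta$ be a smooth twisted form and $\vp$ a quasi-psh function with $\zeta+\ddbar\vp\geq\ve\omega$, $\ve>0$. Then the following holds for all sufficiently small $c>0$. Suppose that $F\subset\{\nu(\vp,\cdot)\geq4c\}$ is compact, that $U$ is an open neighborhood of $E=\{\nu(\vp,\cdot)\geq c\}$, and that $\psi\in C^\infty(U,\R)$ satisfies $\zeta_\psi>0$ on $U\setminus F$. Then there is $u\in C^\infty(X,\R)$ such that $u=\psi$ near $F$ and $\zeta_u>0$ on $X\setminus F$.
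\end{lem}
\begin{proof}
We may assume that $\vp\leq0$. Choose finitely many coordinate systems $w_j$, each defined on a neighborhood of a closed ball $\{|w_j|\leq4\}$, such that the balls $B_j'=\{|w_j|<1\}$ cover $X$. Let $B_j=\{|w_j|<2\}$ and $\chi_j=\delta(1-|w_j|^2)$, where $\delta>0$ is so small that $\ddbar\chi_j\geq-\frac\ve4\omega$ on $\ov{B}_j$. Thus $\chi_j\leq\delta$, with $\chi_j\geq0$ on $B_j'$ and $\chi_j=-3\delta$ on $\partial B_j$.

For small $r>0$, let $\vp_{j,r}$ be the convolution of $\vp$, in the $j$-th chart, with a smooth radial probability density supported in $\{r/2\leq|w|\leq r\}$. The convolutions of the smooth form $\zeta-\ve\omega$ converge uniformly on $\ov B_j$, so for small $r$ we have
\begin{equation}\label{local}
\zeta+\ddbar(\vp_{j,r}+\chi_j)\geq\frac\ve2\omega\quad\textrm{on }\ov B_j.
\end{equation}
Put $\ell=|\log r|$, and let $\Phi_r(x)$ be the supremum of $\vp$ on the geodesic ball of radius $r$ around $x$. We claim that there is $C_0$ such that, for all small $r$,
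\begin{equation}\label{bk}
|\vp_{j,r}-\Phi_r|\leq C_0\,\frac{1+|\Phi_r|}{\ell}\quad\textrm{on }\ov B_j.
\end{equation}

To see this, let $a$ be a large multiple of $|w_j|^2-16$, so that $v=\vp+a$ is psh and nonpositive. For $x\in\ov B_j$ and $0<s<2$ let $\hat v(x,s)$ be the supremum of $v$ on the Euclidean ball of radius $s$ around $x$. It is a convex nondecreasing function of $\log s$. It is therefore continuous in $s$, and by comparing nested balls, also in $x$. Fix $K\geq4$ such that the geodesic ball of radius $r$ lies between the Euclidean balls of radii $r/K$ and $Kr$. Then $\hat v(x,Kr)\geq\Phi_r(x)-C$, and by convexity
$$D:=\hat v(x,Kr)-\hat v(x,r/K)\leq2\log K\,\frac{\hat v(x,1)-\hat v(x,Kr)}{|\log(Kr)|}\leq C\,\frac{1+|\Phi_r(x)|}{\ell}.$$
The number $\Phi_r(x)+a(x)$ differs from $\hat v(x,Kr)$ by at most $D+Cr$. Next let $r/2\leq s\leq r$. On the ball of radius $s$ around $x$, the function $v-\hat v(x,Kr)$ is nonpositive and lies below its Poisson integral, and the Poisson kernel has a positive lower bound on the concentric ball of radius $s/2\geq r/K$. Hence the mean of this function on the sphere of radius $s$ lies in $[-CD,0]$. So $\vp_{j,r}(x)+a(x)$ differs from $\hat v(x,Kr)$ by at most $CD+Cr$, and \eqref{bk} follows.

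Now let $0<c\leq\delta/(6C_0)$, let $F,U,\psi$ be as in the statement, and choose an open set with $E\subset U'\Subset U$. As $s\downarrow0$, the continuous functions $(\hat v(x,1)-\hat v(x,s))/|\log s|$ decrease to $\nu(\vp,x)$. So they are at least $4c$ on $\ov B_j\cap F$, and for small $s$ they are less than $c$ on the compact set $\ov B_j\setminus U'$. Taking $s=Kr$ and $s=r/K$, we find that for small $r$
\begin{equation}\label{regions}
\Phi_r\leq-3c\ell\quad\textrm{on }F,\qquad\Phi_r\geq-\tfrac32c\ell\quad\textrm{on }X\setminus U'.
\end{equation}
Also, by \eqref{bk} and the choice of $c$, at a point of $\ov B_j$ and for small $r$,
\begin{equation}\label{cases}
\begin{split}
\Phi_r\geq-3c\ell&\quad\Longrightarrow\quad|\vp_{j,r}-\Phi_r|\leq\delta,\\
\Phi_r\leq-3c\ell&\quad\Longrightarrow\quad\vp_{j,r}\leq-3c\ell+\delta.
\end{split}
\end{equation}

Consider the functions $u_j=\vp_{j,r}+\chi_j+2c\ell$ on $\ov B_j$ and $u_0=\psi$ on $\ov{U'}$. We fix $r$ so small that all of the above holds and $\frac12c\ell\geq\sup_{U'}|\psi|+3\delta$. From \eqref{regions} and \eqref{cases} we obtain the following.
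\begin{itemize}
\item[(1)] If $\Phi_r(x)\leq-3c\ell$, then $x\in U'$, and $u_j(x)\leq-c\ell+2\delta\leq u_0(x)-\delta$ whenever $x\in\ov B_j$. This applies to all $x\in F$.
\item[(2)] If $\Phi_r(x)\geq-3c\ell$ and $x\in\partial B_j\cap B_i'$, then $u_j(x)\leq u_i(x)-\delta$.
\item[(3)] If $x\in\partial U'\cap B_i'$, then $u_i(x)\geq\frac12c\ell-\delta\geq u_0(x)+\delta$.
\end{itemize}
So at each boundary point of its domain, each of our functions is exceeded by at least $\delta$ by another one, which is defined near that point. Their regularized maximum $u$, with parameter $\delta/4$ (see \cite[Lemma I.5.18]{Dem}), is therefore smooth on $X$, and by (1) it equals $\psi$ near $F$. The regularized maximum is convex, nondecreasing, and commutes with the addition of constants. Hence at every point $\zeta_u$ is bounded below by a convex combination of the forms $\zeta_{u_j}$, $j\geq 0$, which are defined there. Outside $F$ all of these are positive, by \eqref{local} and the assumption on $\psi$.
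\end{proof}

\section{The numerical criterion}\label{sect5}
We can now give the proof of Theorem \ref{nakai}.

\begin{proof}[Proof of Theorem \ref{nakai}]
The set $\cQ$ is open, convex and contained in $\mathcal{P}$, so it is enough to show that every $z\in\ov\cQ\cap\mathcal{P}$ lies in $\cQ$. Fix a closed twisted form $\zeta\in z$. We prove the following statement by induction on $d=\dim Z$:
\begin{center}
{\em for every closed analytic subset $Z\subset X$ there is $\psi\in C^\infty(X,\R)$\\ such that $\zeta_\psi>0$ on a neighborhood of $Z$ in $X$.}
\end{center}
The case $Z=X$ is what we want. If $Z$ is finite or empty the statement is clear, since near each point we can take a large multiple of $|w|^2$.

Let $d\geq1$, and let $\Sigma$ be the union of the singular locus of $Z$ and of its components of dimension less than $d$. By Hironaka's theorem there are a compact K\"ahler manifold $(Y,\omega_Y)$ of pure dimension $d$, possibly disconnected, and a holomorphic map $\pi:Y\to Z$, such that $F=\pi^{-1}(\Sigma)$ is a divisor (possibly empty) and $\pi:Y\setminus F\to Z\setminus\Sigma$ is biholomorphic.

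The class $\pi^*z$ is a limit of classes of closed semipositive twisted forms, so on each component of $Y$ it lies in the closure of the corresponding cone $\cQ$. Since $z\in\mathcal{P}$, its volume on each component is positive. Lemma \ref{current} gives a quasi-psh function $\vp$ on $Y$ with
$$\pi^*\zeta+\ddbar\vp\geq\ve\omega_Y.$$
After adding to $\vp$ a small multiple of $\log|s_F|$, where $s_F$ is the defining section of $F$, and decreasing $\ve$, we may assume that the Lelong numbers of $\vp$ on $F$ have a positive lower bound. Choose $c>0$ so small that $\nu(\vp,\cdot)\geq4c$ on $F$ and that Lemma \ref{glue} applies on each component of $Y$.

By Siu's theorem \cite{Siu}, $E=\{\nu(\vp,\cdot)\geq c\}$ is a nowhere dense analytic subset of $Y$. So $\pi(E)\cup\Sigma$ is analytic of dimension less than $d$, and by induction there is $\psi\in C^\infty(X,\R)$ with $\zeta_\psi>0$ on an open neighborhood $W$ of this set. The form $\pi^*\zeta_\psi$ is positive on $\pi^{-1}(W)\setminus F$, where $\pi$ is an immersion. Lemma \ref{glue} then gives $u\in C^\infty(Y,\R)$, equal to $\psi\circ\pi$ near $F$, with $\pi^*\zeta+\ddbar u>0$ on $Y\setminus F$.

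We may view $u-\psi\circ\pi$ as a smooth function with compact support on the closed submanifold $Z\setminus\Sigma$ of $X\setminus\Sigma$. Extend it to a smooth function $\tau$ with compact support in $X\setminus\Sigma$. The form $\zeta'=\zeta_{\psi+\tau}$ is positive on an open neighborhood $W'$ of $\Sigma$, and its restriction to $Z\setminus\Sigma$ is positive.

It remains to gain positivity in the normal directions. Let $\rho\geq0$ be a smooth function on $X$ which vanishes on $Z$ and equals the squared distance to $Z$ near the compact set $Z\setminus W'$. Then $\ddbar\rho\geq0$ at the points of $Z$. At the points of $Z\setminus W'$ the kernel of the Hermitian form associated to $\ddbar\rho$ is $T^{1,0}Z\oplus T^{0,1}Z$, and $h_{\zeta'}$ is positive definite on this subspace. By compactness, for large $C$ the form $\zeta'+C\ddbar\rho$ is positive at every point of $Z$, and hence near $Z$. This completes the induction.
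\end{proof}

\begin{proof}[Proof of Corollary \ref{comass}]
Denote the left side by $1/t_0$, and let $z_t=\alpha+t[\sigma]-t[\ov\sigma]$ for $t\geq0$. By definition, $z_t\in\cQ$ if and only if $t<t_0$. Hence $t_V\geq t_0$ for all $V$. Since $m_1(z_t)$ does not depend on $t$, Lemma \ref{mass} shows that $t_0<\infty$. Then $z_{t_0}\in\ov\cQ\setminus\cQ$, so $z_{t_0}\notin\mathcal{P}$ by Theorem \ref{nakai}, and $t_V=t_0$ for some $V$.
\end{proof}

\section{Restricted volumes and the Hodge group}\label{sect6}
From now on $n\geq2$. Let $H=H^2(X,\Q)$ and $\NS_\R=\NS_\Q\otimes\R$. For $t\in U(1)$ let $h(t)$ be the automorphism of the ring $H^*(X,\C)$ which acts on $H^{a,b}$ by $t^{a-b}$. The map $\iota$ of Section \ref{sect2} acts on cohomology by $\iota(z)=h(\sqrt{-1})\ov z$. On $H_\C$ it is a conjugate linear involution with fixed space $\cH$, so
$$H_\C=\cH\otimes_\R\C.$$

A {\em Hodge tensor} is an element of one of the $\Q$-vector spaces $H^{\otimes k}\otimes(H^\vee)^{\otimes l}$ which is invariant under $h(U(1))$. It is fixed by conjugation and by $h(\sqrt{-1})$, hence by $\iota$, so it is also a real tensor on $\cH$. We define $G$ to be the identity component of the group of elements of $GL(\cH)$ which fix all Hodge tensors. It is a closed connected subgroup of $GL(\cH)$.

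In particular, $G$ preserves every homogeneous polynomial on $H_\C$ which has rational coefficients and is invariant under $h(U(1))$. Thus for every rational class $\gamma$ of type $(p,p)$ we have
\begin{equation}\label{invariant}
\int_X\gamma\wedge(gz)^{n-p}=\int_X\gamma\wedge z^{n-p},\qquad g\in G,\ z\in\cH.
\end{equation}

\begin{lem}\label{preserve}
The group $G$ preserves $\cQ$.
\end{lem}
\begin{proof}
Taking for $\gamma$ in \eqref{invariant} the class of a subvariety, we see that $G$ preserves all restricted volumes. So the orbit of a point of $\cQ$ is a connected subset of $\mathcal{P}$, and it is contained in $\cQ$ by Theorem \ref{nakai}.
\end{proof}

\begin{lem}\label{fixed}
The space of vectors in $\cH$ fixed by $G$ is $\NS_\R$.
\end{lem}
\begin{proof}
The elements of $\NS_\Q$ are Hodge tensors, so they are fixed. For the converse, let $\mathfrak{g}\subset\mathrm{End}(H_\C)$ be the complex Lie algebra which annihilates all Hodge tensors. It is defined by linear equations, which have rational coefficients in a basis of $H$ and real coefficients in a basis of $\cH$. So $\mathfrak g$ is spanned over $\C$ by its rational elements, and also by the Lie algebra of $G$. By the second property, a vector fixed by $G$ lies in the common kernel of $\mathfrak{g}$. By the first property, this kernel is spanned by elements of $H$. These have type $(1,1)$, because $\mathfrak{g}$ contains the infinitesimal generator of $h$. Hence the vector lies in $(\NS_\Q\otimes\C)\cap\cH=\NS_\R$.
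\end{proof}

Together with Lemma \ref{preserve}, the next result proves Theorem \ref{group}.

\begin{prop}\label{criterion}
The following are equivalent:
\begin{itemize}
\item[(i)] $X$ is projective;
\item[(ii)] for some $1\leq q\leq n-1$, the function $g\mapsto m_q(g[\omega])$ is bounded on $G$;
\item[(iii)] $G$ is compact;
\item[(iv)] $G$ has a fixed point in $\cQ$.
\end{itemize}
\end{prop}
\begin{proof}
If (i) holds, choose $\alpha\in\NS_\Q$ such that $\alpha-[\omega]$ is a K\"ahler class. Then $g[\omega]$ and $\alpha-g[\omega]$ lie in $\cQ$ for all $g\in G$, so $0<m_1(g[\omega])<m_1(\alpha)$. This gives (ii).

Assume (ii). We have $g[\omega]\in\cQ$, and $m_n(g[\omega])=\int_X\omega^n$ by \eqref{invariant}. Since $q<n$, inequality \eqref{kt} shows that $m_1(g[\omega])\leq C$. Let $y\in\cH$ be so small that $[\omega]\pm y\in\cQ$. The two numbers $m_1(g[\omega]\pm gy)$ are positive and their sum is at most $2C$. By Lemma \ref{mass} the classes $g[\omega]\pm gy$ are bounded, and so is $gy$. Thus $g$ and $g^{-1}$ are bounded in $\mathrm{End}(\cH)$, uniformly for $g\in G$. As $G$ is closed in $GL(\cH)$, it is compact.

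If $G$ is compact, the orbit of $[\omega]$ is a compact subset of the convex set $\cQ$, and its average with respect to the Haar measure is a fixed point in $\cQ$.

Finally, by Lemma \ref{fixed} a fixed point in $\cQ$ is a K\"ahler class which lies in $\NS_\R$. The nearby points of $\NS_\Q$ are K\"ahler classes too, and $X$ is projective by Kodaira's theorem.
\end{proof}

\section{Projectivity criteria}\label{sect7}
\begin{proof}[Proof of Theorem \ref{main}]
If $X$ is projective, the $p$-th power of an ample class is rational and big. Conversely, let $\gamma\in H^{2p}(X,\Q)$ contain a closed $(p,p)$ current $T$ such that $T-\ve\omega^p$ is strongly positive, and put $q=n-p$. Let $g\in G$. By Lemma \ref{preserve}, the class $g[\omega]$ contains a closed positive twisted form $\zeta$. By Lemma \ref{linear} (ii), the $(q,q)$ part of $\zeta^q$ is weakly positive, and the other components of $\zeta^q$ pair to zero with $(p,p)$ currents. Therefore, using \eqref{invariant},
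$$\ve\,m_q(g[\omega])=\ve\int_X\omega^p\wedge\zeta^q\leq\int_XT\wedge\zeta^q=\int_X\gamma\wedge(g[\omega])^q=\int_X\gamma\wedge\omega^q.$$
The right side does not depend on $g$, so $X$ is projective by Proposition \ref{criterion}.
\end{proof}

\begin{rem}
The argument produces one obstruction for all rational classes at once. If $X$ is not projective, choose $g_j\in G$ with $m_q(g_j[\omega])\to\infty$ and positive forms $\zeta_j\in g_j[\omega]$, and let $\eta_j$ be the $(q,q)$ part of $\zeta_j^q/m_q(g_j[\omega])$. These are smooth closed weakly positive forms with $\int_X\omega^p\wedge\eta_j=1$, and $\int_X\gamma\wedge\eta_j\to0$ for every rational class $\gamma$ of type $(p,p)$.
\end{rem}

Recall that a polarization of a rational Hodge structure of even weight is a rational symmetric bilinear form $Q$, invariant under $h(U(1))$, such that the Hermitian form $Q(x,\iota y)=Q(x,h(\sqrt{-1})\ov y)$ is positive definite. The cohomology groups of a projective manifold are polarizable, and so are direct sums, substructures and quotients of polarizable Hodge structures.

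\begin{proof}[Proof of Theorem \ref{polar}]
By the facts just recalled, (a) implies (b) and (c).

Assume (b), and let $Q$ be a polarization of $H^{2p}(X,\Q)$. The polynomial $z\mapsto Q(z^p,z^p)$ on $H_\C$ has rational coefficients and is invariant under $h(U(1))$, so it is preserved by $G$. For $z\in\cH$ we have $\iota(z^p)=z^p$, so $Q(z^p,z^p)$ is the square of a Hermitian norm of $z^p$. Hence the classes $(g[\omega])^p$, $g\in G$, are bounded, and so are the numbers $m_p(g[\omega])$. Proposition \ref{criterion} gives (a).

Assume (c). The pullback to $H$ of a polarization of $H/\NS_\Q$ is a Hodge tensor, and on $\cH$ it is positive semidefinite with kernel $\NS_\R$. So $G$ acts by isometries on $\cH/\NS_\R$, and the closure $G'$ of its image is compact. The image $\cQ'$ of $\cQ$ in $\cH/\NS_\R$ is open, convex and $G$-invariant. It is the interior of its closure, so it is also $G'$-invariant. Averaging over $G'$, we find $z\in\cQ$ whose image in $\cQ'$ is fixed.

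Let $g\in G$. The class $y=gz-z$ lies in $\NS_\R$, so it is fixed by $g$, and
$$z+ky=g^kz\in\cQ\quad\textrm{for all }k\in\mathbb{Z}.$$
Since $m_1$ is linear and positive on $\cQ$, we get $m_1(y)=0$. Lemma \ref{mass} then shows that $z+ky$ is bounded, so $y=0$. Thus $z$ is a fixed point of $G$, and Proposition \ref{criterion} gives (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{forms}]
Let $W\subset H$ be the intersection of the kernels of the maps $f^*:H\to H^2(Y,\Q)$, for all $f:Y\to X$ as in the statement. It is the intersection of finitely many of them, so it is a Hodge substructure, and $H/W$ embeds in a finite sum of polarizable Hodge structures. If $W^{2,0}=0$ then $W\subset\NS_\Q$, so $H/\NS_\Q$ is a quotient of $H/W$ and is polarizable. This contradicts Theorem \ref{polar}. Hence there is a holomorphic $2$-form $\sigma\neq0$ whose class lies in $W_\C$. Each $f^*\sigma$ is holomorphic and exact, hence zero.
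\end{proof}

\begin{proof}[Proof of Corollary \ref{fujiki}]
We may assume that $\dim X\geq 2$. There is a composition $Y\to X$ of blowups with smooth centers such that $Y$ is K\"ahler (see \cite[Section 3]{DP}). The Hodge structure $H^2(Y,\Q)$ is the direct sum of $H^2(X,\Q)$ and of the lines spanned by the exceptional divisors, so one is polarizable if and only if the other is. By Theorem \ref{polar} this holds if and only if $Y$ is projective, which by \cite{Mo} is equivalent to $X$ being Moishezon.
\end{proof}

We finish with the example announced in the introduction.

\begin{ex}\label{torus}
Let $\mathbb{H}$ be the quaternions, and $\Gamma\subset\mathbb{H}$ the lattice spanned by $1,\mathbf{i},\mathbf{j},\mathbf{k}$. Choose a unit imaginary quaternion $u=u_1\mathbf{i}+u_2\mathbf{j}+u_3\mathbf{k}$ with $u_1,u_2,u_3$ linearly independent over $\Q$. Let $A$ be the torus $\mathbb{H}/\Gamma$, with the complex structure given by left multiplication by $u$.

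The surface $A$ is not projective. Indeed, a constant real $2$-form $\eta$ has type $(1,1)$ if and only if $\eta(ux,y)+\eta(x,uy)=0$ for all $x,y$. If $\eta$ is rational, the same identity then holds with $u$ replaced by each of $\mathbf{i},\mathbf{j},\mathbf{k}$, so $\eta$ is invariant under left multiplication by all unit quaternions. If $v$ is one which anticommutes with $u$, then $\eta(vx,uvx)=-\eta(x,ux)$, and so $\eta$ is not a K\"ahler form.

Let $X=A^k$ with $k\geq2$, a non-projective torus of dimension $n=2k$. For $a\in\mathbb{H}^k$ consider the map $l_a(x)=\sum x_ja_j$ from $\mathbb{H}^k$ to $\mathbb{H}$. It is left $\mathbb{H}$-linear, hence complex linear. Given a complex $2$-plane in $\mathbb{H}^k$ with basis $e_1,e_2$, some $l_a$ is injective on it. Indeed, if the plane is $\mathbb{H}e_1$ it suffices that $l_a(e_1)\neq0$, and otherwise the values $l_a(e_1),l_a(e_2)$ can be prescribed at will. By approximation and scaling we can take $a\in\Gamma^k$, and by compactness of the Grassmannian finitely many nonzero $a\in\Gamma^k$ suffice for all planes. They define surjective holomorphic maps $l_a:X\to A$. If $dV$ is the flat volume form of mass $1$ on $A$, the $(2,2)$ form
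$$\Psi=\sum_al_a^*dV$$
is closed and strongly positive, and its class $\gamma$ is that of an effective cycle, the sum of the kernels of the maps $l_a$. By construction $\Psi$ is strictly positive on every complex $2$-plane, so $\Psi-\ve\omega^2$ is weakly positive for some $\ve>0$. In particular
$$\int_X\gamma\wedge\alpha_1\wedge\dots\wedge\alpha_{n-2}\geq\ve\int_X\omega^2\wedge\alpha_1\wedge\dots\wedge\alpha_{n-2}$$
for all nef classes $\alpha_1,\dots,\alpha_{n-2}$. Nevertheless $\gamma$ is not big, by Theorem \ref{main}. This failure is invisible to products of K\"ahler classes, and is detected by the powers of twisted classes.
\end{ex}

\end{document}
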